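\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\semb}{\overset{\mathrm s}{\hookrightarrow}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Symplectic Barriers and the Volume Obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a $2n$-dimensional ball, with a suitable codimension-two symplectic submanifold removed, embeds symplectically into any given connected symplectic manifold of larger volume. The same holds for every four-dimensional Weinstein domain. If the removed set may be singular, a similar statement holds for every compact symplectic manifold, with no topological assumption.
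\end{abstract}

\section{Introduction and Results}

Haim-Kislev, Hind, and Ostrover discovered in~\cite{HKHO1} that deleting a symplectic submanifold can decrease the symplectic capacities of a ball. By analogy with Biran's Lagrangian barriers~\cite{B}, they called such a submanifold a \emph{symplectic barrier}. Their examples are unions of parallel affine subspaces of codimension two, and in~\cite{HKHO2} they measured the effect precisely. Removing from the ball of capacity $1$ a linear subspace of K\"ahler angle $t$ leaves capacity $(1+t)/2$, while for finer and finer grids of such subspaces the cylindrical capacity of the complement tends to $t$.

These results rely on the linear structure of $\R^{2n}$, and they concern capacities only. They leave two basic questions. Which symplectic manifolds contain symplectic barriers? And which of the many obstructions to symplectic embeddings survive the removal of a barrier? The second question extends one of Sackel, Song, Varolgunes, and Zhu~\cite{SSVZ}, who asked how much of a ball must be removed before it fits into a thin cylinder. Our first result is that only the volume obstruction survives.

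Throughout the paper $n\geq2$, and $\semb$ denotes a symplectic embedding. An embedding of a compact set means an embedding of a neighborhood of it. We write
\[
E(a_1,\dots,a_n)=\Bigl\{z\in\C^n:\sum_j \pi|z_j|^2/a_j<1\Bigr\},
\]
and we set $B^{2n}(a)=E(a,\dots,a)$ and $Z^{2n}(a)=B^2(a)\times\C^{n-1}$. Target manifolds may have infinite volume.

\begin{theorem}\label{thm-ball}
Let $E\subset\R^{2n}$ be a ball or an ellipsoid, and let $N$ be a connected symplectic $2n$-manifold with $\Vol(E)<\Vol(N)$. Then there is a properly embedded codimension-two symplectic submanifold $\Sigma\subset E$ such that
\[
E\setminus\Sigma\ \semb\ N .
\]
\end{theorem}

For instance, the complement of a barrier in the round ball can fill an arbitrarily large proportion of a given closed symplectic manifold, or of a given bounded domain. In dimension four the source can be much more general.

\begin{theorem}\label{thm-four}
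Let $M$ be a compact connected symplectic four-manifold with non-empty connected boundary, such that $\pi_1(\partial M)\to\pi_1(M)$ is onto. Let $N$ be a connected symplectic four-manifold with $\Vol(M)<\Vol(N)$. Then there is a compact embedded symplectic surface $\Sigma\subset M$, with $\partial\Sigma=\Sigma\cap\partial M$, such that
\[
M\setminus\Sigma\ \semb\ N .
\]
\end{theorem}

The assumption holds for every four-dimensional Weinstein domain, and for the complement of an arbitrarily small open ball in a closed simply connected symplectic four-manifold. Taking $N=Z^4(\delta)$, we see that all these manifolds contain symplectic barriers whose complements have arbitrarily small size with respect to every normalized capacity. Even $\R^{2n}$ contains a barrier.

\begin{theorem}\label{thm-space}
There is a properly embedded codimension-two symplectic submanifold $\Sigma\subset\R^{2n}$ such that every compact subset of $\R^{2n}\setminus\Sigma$ embeds symplectically into $Z^{2n}(1)$. In particular, $\R^{2n}\setminus\Sigma$ has Gromov width at most $1$.
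\end{theorem}

Behind these three theorems is a single construction, which applies to any symplectic manifold and produces a barrier with singularities.

\begin{theorem}\label{thm-general}
Let $M$ be a compact symplectic $2n$-manifold, with or without boundary, and let $N$ be a connected symplectic $2n$-manifold with $\Vol(M)<\Vol(N)$. Then there is a finite union $\cS$ of compact subsets of codimension-two symplectic submanifolds such that every compact subset of $M\setminus\cS$ embeds symplectically into $N$.
\end{theorem}

Note that $\cS$ does not depend on the compact subset, and that nothing is assumed about the topology of $M$ or $N$. Thus every compact symplectic manifold contains such a set $\cS$ that meets all symplectic balls of a prescribed small capacity.

\begin{remark}
Codimension two is optimal in Theorem~\ref{thm-general}. Indeed, a closed $M$ contains a closed singular surface of non-zero area, this surface can be moved off finitely many submanifolds of codimension three, and no neighborhood of it embeds into $\R^{2n}$. For the four-ball, optimality follows from~\cite[Theorem 1.4]{SSVZ}. In dimension at least six we make the barrier smooth only in the situations of Theorems~\ref{thm-ball} and~\ref{thm-space}; the corresponding question for general manifolds with boundary is not settled here.
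\end{remark}

The closest earlier result is due to Opshtein and Schlenk~\cite{OS}. Using polarizations, they showed that the four-ball minus a finite union of \emph{Lagrangian} discs embeds into any given connected four-manifold of larger volume, extending~\cite{SSVZ} and its appendix by Brendel. Theorem~\ref{thm-general} can also be viewed as a sharpening of Katok's approximation lemma~\cite{K}, in which one discards a set of small measure containing the codimension-one walls of a fine subdivision.

Our method is to keep those walls. We divide the manifold into small cells, pack the cells into $N$ as Katok does, and stretch each wall along its characteristics into a long ribbon joining the two adjacent cells. Shears of this kind are familiar from symplectic folding~\cite{LM,Sch,G,SSVZ}. Two observations make the construction work. First, when the codimension-two faces of a cell are symplectic, the ribbons leave the cell without crossing one another. Second, after further symplectic cuts, a ribbon falls apart into strands that can follow any smooth route through the gaps of the packing. In dimension four the singularities of the removed set form a graph, which we then push out of the manifold.

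\section{Cells and Ribbons}\label{sec-cells}

In this section we construct the cells, pull them apart inside an auxiliary symplectic manifold $H$, and embed $H$ smoothly into the target. Let $(W,\omega)$ be a symplectic $2n$-manifold without boundary. We assume either that $M\subset W$ is compact, or that $M=W=\R^{2n}$. Our conventions are $\iota_{X_f}\omega=df$ and $\{f,g\}=dg(X_f)$, so that $X_y=\partial_x$ for $\omega=dx\wedge dy$.

Fix a compatible metric and a relatively compact open neighborhood $W_0$ of $M$. When $M=\R^{2n}$, take the Euclidean metric and $W_0=\R^{2n}$. For every point $p$ near $\overline{W_0}$ choose a Darboux chart that is centered at $p$ and isometric at $p$, with uniform bounds on all derivatives. Its dilation by $1/\eps$ will be called the \emph{rescaled chart} at $p$. In it $\omega$ is $\eps^2$ times the standard form, and we suppress this constant factor.

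Given points $p_i$, we call $i$ and $j$ \emph{neighbors} if $0<\dist(p_i,p_j)\leq5\eps$, and we write $q_{ij}$ for the position of $p_j$ in the rescaled chart at $p_i$. The following general position statement is in the spirit of Thurston's jiggling lemma~\cite{T}.

\begin{lemma}\label{lem-net}
There is $c_0=c_0(n)>0$ such that for every small $\eps$ one can find a $0.8\eps$-separated set $\{p_i\}$, which is $1.1\eps$-dense in $W_0$, with
\begin{equation}\label{eq-area}
|\omega(q_{ij},q_{ik})|\geq c_0\quad\text{whenever $j\neq k$ are neighbors of $i$.}
\end{equation}
\end{lemma}

\begin{proof}
Start with a maximal $\eps$-separated subset of $W_0$, and move its points one after the other, each by at most $\eps/10$. When moving a point $p$, work in the rescaled chart at its initial position, and consider all pairs $p',p''$ of points that have already been placed and lie within distance $12$. Their number is bounded in terms of $n$. For each pair, the inequality $|\omega(p'-p,p''-p)|<2c_0$ confines $p$ to a slab of width $O(c_0)$. If $c_0$ is small, $p$ can be placed outside all these slabs. The quantity $|\omega(p'-p,p''-p)|$ is symmetric in the three points, and it changes by $O(\eps)$ under a passage to a nearby rescaled chart. This gives~\eqref{eq-area}.
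\end{proof}

Choose weights $w_i$ with $|w_i|\leq\eps^3$; they will matter only in Section~\ref{sec-smooth}. Set
\[
P_i=\dist(\cdot,p_i)^2+w_i,\qquad C_i=\{z\in W_0: P_i(z)\leq P_j(z)\text{ for all }j\}.
\]
The sets $C_i$ that meet $M$ are called \emph{cells}, and the others are discarded. Let $U$ be the set of points of $W_0$ that lie in no discarded set. It is an open neighborhood of $M$, covered by the cells. A non-empty intersection of two distinct cells is called a \emph{wall}.

For neighbors $i,j$ put $f_{ij}=\eps^{-2}(P_i-P_j)=-f_{ji}$. On any ball of fixed radius in the rescaled chart at $p_i$ one has, together with derivatives,
\begin{equation}\label{eq-linear}
f_{ij}(z)=2\langle z,q_{ij}\rangle-|q_{ij}|^2+O(\eps).
\end{equation}
In this chart, for small $\eps$, a cell $C_i$ contains the ball of radius $1/3$ and is contained in the ball of radius $1.2$. Inside the ball of radius $2$ it is defined by the inequalities $f_{ij}\leq0$, where $j$ runs over the neighbors of $i$. It is star-shaped, since each $f_{ij}$ has positive radial derivative on its zero set. Let $B_i$ be the closed ball of radius $R$ in the rescaled chart, where $R$ is a large constant to be fixed shortly. By~\eqref{eq-area} and~\eqref{eq-linear}, for small $\eps$,
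\begin{equation}\label{eq-bracket}
\{f_{ij},f_{ik}\}\neq0\ \text{ on }B_i\quad\text{whenever $j\neq k$ are neighbors of $i$.}
\end{equation}
In particular, the intersection of three cells lies in a codimension-two symplectic submanifold.

Let $F=C_i\cap C_j$ be a wall, with $i<j$, and put $m=2n-2$. Near $B_i\cup B_j$ there are Darboux coordinates $(x,y,\zeta)\in\R\times\R\times\R^m$, centered at a point of $F$, in which $y$ is a positive constant multiple of $f_{ij}$, and which are $C^1$-close to unitary affine coordinates of the rescaled chart. To obtain them, start with affine coordinates adapted to~\eqref{eq-linear}, replace the second one by the appropriate multiple $y$ of $f_{ij}$, and transport $(y,\zeta)$ from the hyperplane $\{x=0\}$ by the flow of $X_y$. We write $e=\partial_x$.

Consider the solid cylinder $|(y,\zeta)|\leq4$. Going forward, it leaves $B_i$ transversally through a disc in $\partial B_i$. Going backward, it leaves $B_j$ through a disc in $\partial B_j$. By~\eqref{eq-area}, the directions of the fields $X_{f_{ij}}$, for fixed $i$ and different $j$, make angles that are bounded from below. We can therefore fix $R=R(n)$ so that, for all small $\eps$, the discs in $\partial B_i$ that belong to different walls are disjoint. Put $L=3R$ and
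\[
T_F=\{-4\leq x\leq L+4,\ |(y,\zeta)|\leq4\}.
\]
Take the \emph{disjoint} union of the balls $B_i$, one for each cell. For each wall $F$ as above, glue the initial part of $T_F$ to $B_i$ by the identity, and its final part to $B_j$ by the translation by $-Le$. The result is a symplectic manifold $(H,\omega)$, obtained from the balls by attaching one $1$-handle for each wall. The cells $C_i\subset B_i$ are disjoint subsets of $H$. In the coordinates of $T_F$,
\begin{equation}\label{eq-sides}
C_i\subset\{y\leq0,\ |x|\leq2.5\},\qquad C_j\subset\{y\geq0,\ |x-L|\leq2.5\},
\end{equation}
and no other cell meets $T_F$. For $a\in F$ we call $a+[0,L]e\subset T_F$ the \emph{thread} of $a$. The union $\cR_F=F+[0,L]e$ of these threads is the \emph{ribbon} of $F$, and $F$ and $F+Le$ are its \emph{ends}.

\begin{lemma}\label{lem-ribbons}
A ribbon meets the cells exactly in its ends, and two distinct ribbons meet only inside the cells. Moreover, if $F\neq F'$ and the threads of $a\in F$ and $a'\in F'$ meet, then $a$ or $a'$ lies in three cells of $W$.
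\end{lemma}

\begin{proof}
The first assertion holds because $C_i\cap\{f_{ij}=0\}$ is the wall $C_i\cap C_j$. Threads of different walls can meet only in some ball $B_i$, with $F=C_i\cap C_j$ and $F'=C_i\cap C_k$. Inside $B_i$ they are the forward trajectory of $X_{f_{ij}}$ from $a$ and the forward trajectory of $X_{f_{ik}}$ from $a'$. This is true whatever the order of the indices, since $f_{ij}=-f_{ji}$. At a common point $z$ one has $f_{ij}(z)=f_{ik}(z)=0$. By~\eqref{eq-bracket} we may assume, after interchanging $j$ and $k$, that $\{f_{ij},f_{ik}\}<0$ on $B_i$. Then $f_{ik}$ decreases strictly along the first trajectory, starting from the value $f_{ik}(a)\leq0$. Hence $z=a$, and $a\in C_i\cap C_j\cap C_k$.
\end{proof}

We now embed $H$ smoothly into the target. The proof of Theorem~\ref{thm-ball} requires some control on the image, so we allow the following data:
\begin{equation}\label{eq-nested}
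\begin{gathered}
M_1\subset\dots\subset M_k=M\ \text{ compact},\qquad N_1\subset\dots\subset N_k=N\ \text{ open and connected},\\
\Vol(M_l)<\Vol(N_l)<\infty\quad\text{for all }l,
\end{gathered}
\end{equation}
where the boundaries of the $M_l$ in $W$ and of the $N_l$ in $N$ have measure zero.

\begin{proposition}\label{prop-packing}
Assume~\eqref{eq-nested}. For small $\eps$ there is a smooth embedding $g:H\to N$ that is symplectic near the cells, such that $g(B_i)\subset N_l$ whenever $C_i$ meets $M_l$, and $g(T_F)\subset N_l$ whenever $F$ meets $M_l$.

If $M=\R^{2n}$, then for small $\eps$ there is a smooth injective immersion $g:H\to Z^{2n}(1)$ that is symplectic near the cells.
\end{proposition}

\begin{proof}
Call the interiors of $M_l\setminus M_{l-1}$ and of $N_l\setminus N_{l-1}$ \emph{layers}, where $M_0=N_0=\emptyset$. Reserve a closed Darboux cube $Q_0\subset N_1$ with $\Vol(M_l)+2\Vol(Q_0)<\Vol(N_l)$ for all $l$, and let $0<\nu<\Vol(Q_0)$. Fill the layers of $M$, and the layers of $N$ outside $Q_0$, by finitely many disjoint closed Darboux cubes of one common size, leaving out volume at most $\nu$ on either side. For every $l$ there are at least as many of these cubes in $N_l$ as in $M_l$. We can thus assign distinct cubes of $N$ to the cubes of $M$, so that cubes in $M_l$ go to cubes in $N_l$. Fix $\kappa>0$ such that the assigned cubes, dilated about their centers by $1+\kappa$, still lie in their layers and are disjoint from one another and from $Q_0$.

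If a cell $C_i$ lies in a cube of $M$, send it to the assigned cube and translate it by $\kappa p_i$, in coordinates centered at the center of the cube. For small $\eps$ the translated cells are disjoint. Indeed, suppose that $z_i+\kappa p_i=z_j+\kappa p_j$ with $z_i\in C_i$, $z_j\in C_j$ and $i\neq j$. Then $(1+\kappa)(p_j-p_i)=(z_i-p_i)-(z_j-p_j)$, so $i$ and $j$ are neighbors. By~\eqref{eq-linear},
\[
f_{ij}(z_i)-f_{ij}(z_j)=2\kappa|q_{ij}|^2+O(\eps)>0,
\]
which contradicts $f_{ij}(z_i)\leq0\leq f_{ij}(z_j)$.

Every other cell meets the complement in $M$ of the open cubes. For small $\eps$ these cells have total volume at most $2\nu$, so their number is at most $C(n)\nu\eps^{-2n}$. Each of them lies in a Darboux cube of side $4\eps$. If $\nu$ was chosen small enough, they can be placed disjointly in $Q_0$.

We now have disjoint symplectic embeddings of small neighborhoods of the cells. Since $C_i$ is star-shaped, there is a radial embedding of $B_i$ into its neighborhood which is the identity near $C_i$. Composing, we define $g$ on the balls. Each $g(B_i)$ is a smooth closed ball inside one layer, so the complement of these balls in $N_l$ is connected for every $l$. For each wall $F$, join the images of its two attaching discs by an arc in this complement, where $l$ is the least index such that $F$ meets $M_l$. The arcs can be taken disjoint. As $g$ preserves the orientation, it extends over the $1$-handles, with images close to the discs and the arcs.

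If $M=\R^{2n}$, translate the cells to a locally finite disjoint family in $Z^{2n}(1)$, and proceed in the same way, adding the handles one at a time.
\end{proof}

\section{The Complement of a Singular Barrier}\label{sec-singular}

The goal of this section is Theorem~\ref{thm-general}. It remains to correct the map $g$ along the ribbons, and this is done in the following proposition.

\begin{proposition}\label{prop-cutting}
Let $N$ be a symplectic $2n$-manifold, and let $g:H\to N$ be a smooth injective immersion that is symplectic near the cells. Then there is a set $\cS\subset W$ with the following properties.
\begin{enumerate}
\item $\cS$ is a locally finite union of compact subsets of the walls, each of which lies in a codimension-two symplectic submanifold.
\item Every compact set $A\subset U\setminus\cS$ admits a symplectic embedding $\phi$ into $N$.
\end{enumerate}
Moreover, given a neighborhood of each wall, one can choose $\phi$ so that every $z\in A$ either lies in a cell $C_i$ and has $\phi(z)\in g(C_i)$, or lies in the given neighborhood of a wall $F$ and has $\phi(z)\in g(T_F)$.
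\end{proposition}

Let $\omega'$ be the pullback by $g$ of the symplectic form of $N$. It agrees with $\omega$ near the cells, and we have to embed $A$ into $(H,\omega')$. The plan is as follows. Near a single line the two forms are equivalent, by a map of bounded distortion. We therefore cut each ribbon into thin strands, and lift adjacent strands to different heights, so that each has room for this distortion. The cuts must be slightly tilted in order to be symplectic. As a result adjacent strands overlap near the cells, and a last small perturbation separates them.

We begin with some preparation. Fix a wall $F$, and work in the coordinates of $T_F$. Let $\rho$ be the Euclidean distance to the union of the two ends of $\cR_F$. Choose $0<r<1/20$, depending on $F$, such that $\omega'=\omega$ on $\{\rho\leq6r\}$. By an \emph{axis} we mean a segment $[-3,L+3]\times\{(y,\zeta)\}$ with $|(y,\zeta)|\leq3$.

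\begin{lemma}\label{lem-axis}
There are $r_0,\Lambda>0$ such that for every axis $\gamma$ there is an embedding $\varphi_\gamma$ of the $r_0$-neighborhood of $\gamma$ into $T_F$ with
\[
\varphi_\gamma^*\omega'=\omega,\qquad \varphi_\gamma(z)=z\ \text{ if }\rho(z)\leq5r,\qquad |\varphi_\gamma(z)-z|\leq\Lambda\dist(z,\gamma).
\]
\end{lemma}

\begin{proof}
Prolong $\gamma$ slightly at both ends. The linear isomorphisms $S$ with $Se=e$ and $S^*\omega'_{\gamma(x)}=\omega$ form a bundle over $\gamma$. Its fiber is the stabilizer of a non-zero vector in $\mathrm{Sp}(2n,\R)$, which is connected. Hence there is a smooth section $S(x)$ that equals the identity where $\rho(\gamma(x))\leq5.5r$. For $v\perp e$ set $\varphi_0(\gamma(x)+v)=\gamma(x)+S(x)v$. The closed form $\varphi_0^*\omega'-\omega$ vanishes at the points of $\gamma$. For small $v$ it also vanishes over those $x$ with $\rho(\gamma(x))<5.5r$. Its primitive given by the radial homotopy in $v$ vanishes over the same $x$, and is $O(|v|^2)$. Moser's argument now corrects $\varphi_0$, near $\gamma$, to an embedding that has the first two properties and fixes $\gamma$. The third property follows from a bound on its derivative.

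The construction can be carried out smoothly for all axes close to a given one. The set of axes is compact, so $r_0$ and $\Lambda$ can be chosen uniformly.
\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-cutting}}]
By Lemma~\ref{lem-ribbons}, the compact sets $\cR_F\cap\{\rho\geq r/2\}$ have pairwise disjoint open neighborhoods $V_F\subset T_F$, each of which is disjoint from the cells and from the other ribbons. For each wall choose $0<\eta<r$ such that $V_F$ contains the $2\eta$-neighborhood of $\cR_F\cap\{\rho\geq r/2\}$.

\medskip
{\it Step 1. The cuts.}
Fix a wall $F$ and an even integer $K>2(\Lambda+1)m$. Number the elements of $(\Z/K\Z)^m$ from $1$ to $K^m$, in such a way that an element with more even entries gets a larger number. For $\alpha\in\Z^m$, let $c_\alpha$ be the number of its residue class.

For $1\leq c\leq K^m$ choose a smooth function $\chi_c:\{y=0\}\to[0,\eta cK^{-m}]$ that vanishes on $\{\rho\leq r\}$ and equals $\eta cK^{-m}$ on $\{\rho\geq2r\}$. We require that $\chi_{c+1}$ take its maximal value on a neighborhood of the support of $\chi_c$. Next choose $d>0$ so small that
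\begin{equation}\label{eq-d}
2(\Lambda+1)md<\min(r,r_0),\qquad Kd<\eta K^{-m},
\end{equation}
and that $\chi_{c'}$ is maximal on the closed $2md$-neighborhood of the support of $\chi_c$ whenever $c'>c$.

Let $b\in\R^m$ be arbitrary. The \emph{cuts} of $F$ are its intersections with the affine subspaces
\begin{equation}\label{eq-cuts}
y=0,\qquad \zeta_s=b_s+d\bigl(l+(-1)^l x/12\bigr),\qquad 1\leq s\leq m,\ l\in\Z .
\end{equation}
These subspaces are symplectic, since they lie in $\{y=0\}$ and are transverse there to the characteristic direction $e$. We define $\cS$ to be the union of all triple intersections of cells and all cuts of all walls. It satisfies assertion 1.

The subspaces~\eqref{eq-cuts} divide $\{y=0,\ |x|<3\}$ into the open convex pieces
\[
\Pi_\alpha=\Bigl\{\alpha_s+(-1)^{\alpha_s}\frac{x}{12}<\frac{\zeta_s-b_s}{d}<\alpha_s+1-(-1)^{\alpha_s}\frac{x}{12}\ \text{ for all }s\Bigr\},\qquad\alpha\in\Z^m .
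\]
On $\Pi_\alpha$ one has $|\zeta-\zeta^\alpha|<md$, where $\zeta^\alpha_s=b_s+d(\alpha_s+\frac12)$. As $x$ increases, the intervals with even $\alpha_s$ shrink and those with odd $\alpha_s$ grow. Along a line in the direction $e$, an entry of $\alpha$ can therefore change only from even to odd. Consequently,
\begin{equation}\label{eq-order}
\text{if such a line meets $\Pi_\alpha$ and later $\Pi_\beta\neq\Pi_\alpha$, then }c_\alpha>c_\beta .
\end{equation}

From now on we fix a compact set $A\subset U\setminus\cS$. It suffices to embed its interior, since $A$ may be enlarged. The set $A\cap F$ is the disjoint union of finitely many non-empty compact sets $A_\alpha=A\cap F\cap\Pi_\alpha$. We call $\cR_\alpha=A_\alpha+[0,L]e$ a \emph{strand}. Altogether there are finitely many strands.

\medskip
{\it Step 2. Lifting the strands and correcting the form.}
Set
\[
h_\alpha(x)=\chi_{c_\alpha}(x,0,\zeta^\alpha),\qquad \lambda_\alpha(x,y,\zeta)=(x,\,y+h_\alpha(x),\,\zeta).
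\]
The map $\lambda_\alpha$ preserves $\omega$. By the choice of $d$,
\begin{equation}\label{eq-heights}
h_\alpha\geq h_\beta\quad\text{if }c_\alpha>c_\beta\text{ and }\cR_\alpha\cap\cR_\beta\neq\emptyset .
\end{equation}
Let $\gamma_\alpha$ be the axis with $(y,\zeta)=(\eta c_\alpha K^{-m},\zeta^\alpha)$. For $\alpha\neq\beta$ one has
\begin{equation}\label{eq-axes}
\dist(\gamma_\alpha,\gamma_\beta)\geq Kd>2(\Lambda+1)md .
\end{equation}
Indeed, if $c_\alpha=c_\beta$ then $\alpha\equiv\beta$ modulo $K$, and otherwise the heights of the two axes differ by at least $\eta K^{-m}$.

If $z\in\cR_\alpha$ and $\rho(z)\geq2.5r$, then $h_\alpha$ is maximal at $z$, so $\lambda_\alpha(z)$ lies within $md$ of $\gamma_\alpha$. We can thus define, near $\cR_\alpha$,
\[
\Psi_\alpha=\begin{cases}\lambda_\alpha&\text{on }\{\rho<4r\},\\ \varphi_{\gamma_\alpha}\circ\lambda_\alpha&\text{on }\{\rho>2.5r\}.\end{cases}
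\]
Since $\eta<r$, the two formulas agree on the overlap, and $\Psi_\alpha^*\omega'=\omega$. Furthermore $|\Psi_\alpha-\lambda_\alpha|\leq\Lambda md<\eta$, and $\Psi_\alpha$ is the identity near $\cR_\alpha\cap\{\rho\leq r/2\}$. Hence, on a neighborhood of $\cR_\alpha$,
\begin{equation}\label{eq-dichotomy}
\Psi_\alpha(z)=z\quad\text{or}\quad\Psi_\alpha(z)\in V_F .
\end{equation}

Suppose that $\Psi_\alpha(z)=\Psi_\beta(w)$, where $z\in\cR_\alpha$ and $w\in\cR_\beta$ lie in strands of the same wall. The maps $\lambda_\alpha,\lambda_\beta$ preserve $(x,\zeta)$, so $|z-w|\leq2\Lambda md<r$. If one of the two points has $\rho\geq4r$, then both have $\rho>3r$, and their common image is within $(\Lambda+1)md$ of both $\gamma_\alpha$ and $\gamma_\beta$. By~\eqref{eq-axes} we get $\alpha=\beta$, and then $z=w$. If both points have $\rho<4r$, then $\lambda_\alpha(z)=\lambda_\beta(w)$, and again $z=w$.

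It follows that $\Psi_\alpha$ embeds a neighborhood of $\cR_\alpha$, and that the images of two distinct strands of $F$ can meet only at images of points of $\cR_\alpha\cap\cR_\beta\cap\{\rho<4r\}$. Strands of different walls are disjoint by Lemma~\ref{lem-ribbons}, because no point of $A$ lies in three cells. By~\eqref{eq-dichotomy}, their images are disjoint as well.

\medskip
{\it Step 3. Separating the strands near the cells.}
In the hyperplane $\{y=0\}$, choose a convex open neighborhood $O_\alpha$ of $A_\alpha$ with compact closure in $\Pi_\alpha$. Let $\theta_\alpha(x,\zeta)\in[0,1]$ be a smooth function that equals $0$ on $O_\alpha$ and $1$ outside $\Pi_\alpha$. On $O_\alpha+\R e$ there is a unique smooth function $\Theta_\alpha$ that vanishes on $O_\alpha$ and satisfies $\partial_x\Theta_\alpha=\theta_\alpha$. On the same set choose a smooth function $U_\alpha$ with
\[
U_\alpha(x,\zeta)=\begin{cases}c_\alpha\,\Theta_\alpha(x,\zeta)&\text{for }x\leq3,\\ (c_\alpha-K^m-1)\,\Theta_\alpha(x-L,\zeta)&\text{for }x\geq L-3.\end{cases}
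\]
We regard it as a function independent of $y$, and put $u_\alpha=\partial_xU_\alpha$. The Hamiltonian flow $\mu^\tau_\alpha$ of $-U_\alpha$ is defined near $\cR_\alpha$ for small $\tau\geq0$. It preserves $x$, satisfies $\dot y=u_\alpha$, and is the identity near $A_\alpha$ and near $A_\alpha+Le$. Note that
\begin{equation}\label{eq-signs}
u_\alpha\geq0\ \text{ for }x\leq3,\qquad u_\alpha\leq0\ \text{ for }x\geq L-3 .
\end{equation}

Let $z\in\cR_\alpha\cap\cR_\beta\cap\{\rho<4r\}$, where the line through $z$ meets $\Pi_\alpha$ before $\Pi_\beta$. Then $c_\alpha>c_\beta$ by~\eqref{eq-order}. We claim that
\begin{equation}\label{eq-speeds}
u_\alpha(z)>u_\beta(z).
\end{equation}
Indeed, either $x(z)<3$ or $x(z)>L-3$. The point $z$ lies at or after a point of $A_\beta$, and so it is outside $\Pi_\alpha$. In the first case this gives $u_\alpha(z)=c_\alpha>c_\beta\geq u_\beta(z)$. Likewise $z-Le$ lies at or before a point of $A_\alpha$, and so it is outside $\Pi_\beta$. In the second case this gives $u_\beta(z)=c_\beta-K^m-1<c_\alpha-K^m-1\leq u_\alpha(z)$.

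Put $\Phi_\alpha=\Psi_\alpha\circ\mu_\alpha^\tau$. For small $\tau>0$, the sets $\Phi_\alpha(\cR_\alpha)$, taken over all strands of all walls, are pairwise disjoint. Otherwise there would be two distinct strands, a sequence $\tau\to0$, and points $z_\tau\in\cR_\alpha$, $w_\tau\in\cR_\beta$ with the same image. By Step 2, the strands belong to one wall, and after passing to a subsequence both points converge to some $z$ with $\rho(z)<4r$. Order $\alpha,\beta$ as above. Near $z$ we have $\Psi_\alpha=\lambda_\alpha$ and $\Psi_\beta=\lambda_\beta$. Thus $z_\tau$ and $w_\tau$ have the same coordinate $x_\tau$, and comparing the $y$-coordinates of their images gives
\[
h_\alpha(x_\tau)+\tau u_\alpha(z)=h_\beta(x_\tau)+\tau u_\beta(z)+o(\tau).
\]
This contradicts~\eqref{eq-heights} and~\eqref{eq-speeds}. We fix such a small $\tau$.

\medskip
{\it Step 4. The embedding.}
For a wall $F=C_i\cap C_j$ and $\delta>0$, consider the subset $A\cap(C_i\cup C_j)\cap\{|y|\leq\delta\}$ of $W$. As $\delta\to0$ it decreases to $A\cap F$. For small $\delta$ it thus splits into \emph{slabs} $A_\alpha^\delta$, contained in arbitrarily small neighborhoods of the sets $A_\alpha$, and all the slabs of all walls are disjoint. Let $\upsilon:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. The symplectic shear
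\[
\sigma(x,y,\zeta)=\bigl(x+L\,\upsilon(y/\delta),\,y,\,\zeta\bigr)
\]
maps $A^\delta_\alpha$ into a small neighborhood of $\cR_\alpha$ in $T_F$.

Define $\phi_0:A\to H$ as follows. On $A_\alpha^\delta$ let $\phi_0=\Phi_\alpha\circ\sigma$. A point of $A$ outside the slabs lies in exactly one cell $C_i$, and we map it by the inclusion $C_i\subset B_i\subset H$. Since $\Phi_\alpha$ is the identity near $A_\alpha$ and $A_\alpha+Le$, the two prescriptions agree where $\delta/2\leq|y|\leq\delta$. Hence $\phi_0$ is smooth on $\Int A$, and $\phi_0^*\omega'=\omega$.

By Step 3, for small $\delta$ the map $\phi_0$ is injective on the union of the slabs. It is clearly injective on the rest of $A$. Suppose that $\phi_0(z)=\phi_0(z')$, where $z\in A^\delta_\alpha$ and $z'$ is outside the slabs. The common image lies in a cell, so by~\eqref{eq-dichotomy} it equals $\mu^\tau_\alpha(\sigma(z))$, and the cell is $C_i$ or $C_j$. If it is $C_i$, then~\eqref{eq-sides} and~\eqref{eq-signs} give $-\delta\leq y(z)\leq y(z')\leq0$. If it is $C_j$, they give $0\leq y(z')\leq y(z)\leq\delta$. In either case $z'$ lies in a slab, a contradiction.

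Thus $\phi=g\circ\phi_0$ is a symplectic embedding. The last assertion of the proposition holds once $\delta$ is small enough.
\end{proof}

\begin{corollary}\label{cor-nested}
Assume~\eqref{eq-nested}, and let $\cS$ be the set given by Propositions~\ref{prop-packing} and~\ref{prop-cutting}. Then every compact set $A\subset M\setminus\cS$ admits a symplectic embedding $\phi$ into $N$ with $\phi(A\cap M_l)\subset N_l$ for all $l$.
\end{corollary}

\begin{proof}
In Proposition~\ref{prop-cutting}, take for each wall $F$ a neighborhood that is disjoint from every $M_l$ which $F$ does not meet.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-general}}]
Extend $M$ beyond its boundary to a symplectic manifold $W$. If necessary, replace $N$ by a connected open subset whose volume is finite and larger than that of $M$. Now apply Corollary~\ref{cor-nested} with $k=1$.
\end{proof}

\section{The Complement of a Smooth Barrier}\label{sec-smooth}

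We turn to Theorems~\ref{thm-ball}, \ref{thm-four}, and~\ref{thm-space}. The work is four-dimensional. We first identify the singular set of $\cS$, then move it out of the region of interest, and finally pass from compact subsets of the complement to the whole complement. By a \emph{graph} in a manifold we mean a locally finite union of points and of smooth compact arcs, the \emph{edges}, which meet only at their endpoints.

\begin{lemma}\label{lem-generic}
Let $n=2$. The weights $w_i$ and the vectors $b$ in~\eqref{eq-cuts} can be chosen so that there is a graph $G\subset U$ for which $(\cS\cap U)\setminus G$ is a properly embedded symplectic surface in $U\setminus G$. This surface has no compact components.
\end{lemma}

\begin{proof}
By Sard's theorem we may choose the weights so that, at every point lying in cells $C_{i_0},\dots,C_{i_p}$, the functions $P_{i_0}-P_{i_s}$ with $1\leq s\leq p$ have independent differentials. The estimates of Section~\ref{sec-singular} do not depend on $b$. We choose the numbers $b_s$ for all walls one after the other, so that the hypersurfaces defined by the second equation in~\eqref{eq-cuts} are transverse to all intersections of the hypersurfaces introduced earlier. Two cuts of one wall with the same index $s$ are disjoint.

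Near any point of $U$, the functions defining the cells and cuts through that point are now part of a coordinate system. In these coordinates the cells, walls, and cuts are polyhedral cones. Let $G$ consist of the points of $U$ that lie in at least four cells, or in three cells and a cut, or in two cuts of one wall. Locally $G$ is a point or a finite union of rays, so it is a graph. Any other point of $\cS\cap U$ lies in exactly three cells and no cut, or in exactly two cells and one cut. Near such a point $\cS$ is a smooth symplectic surface. Each component of this surface stays in one cell, where $\omega$ is exact, and hence it is not compact.
\end{proof}

From now on $\cS$ and $G$ are chosen in this way. The first part of the next lemma is an instance of Gromov's $h$-principle for subcritical isotropic embeddings~\cite{Gr}. We include the short proof.

\begin{lemma}\label{lem-push}
Let $Y$ be a connected symplectic four-manifold, and let $O\subset Y$ be a non-empty connected open set such that $\pi_1(O)\to\pi_1(Y)$ is onto.
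\begin{enumerate}
\item If $G\subset Y$ is a graph and $G\setminus O$ is compact, then there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $Y$ with $\psi(G)\subset O$.
\item Every class in $H_2(Y,O;\Z)$ is a sum of classes of embedded symplectic discs with boundary in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only finitely many vertices lie outside $O$. Move them into $O$ by Hamiltonian isotopies supported near paths that avoid the other vertices. After this, finitely many edges are not contained in $O$, and we treat them one at a time.

Let $\gamma_0$ be such an edge. By assumption it is homotopic, relative to neighborhoods of its endpoints, to a path in $O$. In dimension four a generic homotopy is an isotopy $\gamma_\tau$, $0\leq\tau\leq1$, whose moving part avoids the rest of $G$. Let $a(\tau)$ be the symplectic area swept out up to time $\tau$. Choose a small Darboux chart in $O$ that meets the graph, at all times, only in a stationary piece of $\gamma_0$, and in which this piece is the $x_1$-axis. Replace the piece by the helix
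\[
y_1=0,\qquad x_2=\beta(x_1)\cos(kx_1),\qquad y_2=v(\tau)\beta(x_1)\sin(kx_1),
\]
where $\beta$ is a small bump function. The linear isotopy from the axis to the curve with $v=0$ sweeps out no area. The action of the helix is
\[
\int x_2\,dy_2=v(\tau)\Bigl(\frac k2\int\beta^2\,dx_1+O(1)\Bigr).
\]
For large $k$ we can therefore choose $v(\tau)\in[-1,1]$, proportional to $a(\tau)$, so that the total swept area vanishes for every $\tau$.

For the modified isotopy, the restriction of $\omega(\partial_\tau\gamma_\tau,\cdot)$ to $\gamma_\tau$ is the differential of a function that vanishes near both endpoints. Extend this function to a Hamiltonian whose differential at the points of $\gamma_\tau$ is $\omega(\partial_\tau\gamma_\tau,\cdot)$, and whose compact support avoids the rest of $G$. Its flow moves the edge into $O$ and fixes the rest of $G$. This proves assertion 1.

The pair $(Y,O)$ is $1$-connected, so every class in $H_2(Y,O;\Z)$ is a sum of classes of maps $(D^2,\partial D^2)\to(Y,O)$. Given such a map, take a small symplectic disc in $O$, and regard its boundary as a graph with two edges. Apply the preceding argument to one edge, using a homotopy to a path in $O$ whose trace represents the given class. The helix stays in $O$, so the image of the disc represents this class. This proves assertion 2.
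\end{proof}

The next lemma extends an observation made for a linear subspace in~\cite[Section 2]{HKHO2}.

\begin{lemma}\label{lem-open}
Let $M'$ be a compact symplectic four-manifold with boundary, and let $M\subset\Int M'$ be compact. Let $\Sigma\subset M'$ be a properly embedded symplectic surface, transverse to $\partial M'$, whose components $\Sigma_\nu$ all have non-empty boundary. Suppose that
\[
\sum_\nu s_\nu[\Sigma_\nu]=0\ \text{ in }H_2(M',\partial M';\R)\quad\text{for some numbers }s_\nu>0 .
\]
Then there are symplectic embeddings of $M\setminus\Sigma$ into compact subsets of $\Int M'\setminus\Sigma$ that are arbitrarily $C^0$-close to the inclusion.
\end{lemma}

\begin{proof}
Extend $M'$ and $\Sigma$ slightly beyond the boundary. The normal bundle of $\Sigma_\nu$ is trivial, so $\Sigma_\nu$ has a product neighborhood with symplectic form $\omega|_{\Sigma_\nu}+dI\wedge d\theta$. Here $I\geq0$ and $\theta\in\R/\Z$ are action-angle coordinates on a small normal disc. Let $\chi(I)$ be a cut-off function equal to $1$ near $I=0$, and put $\vartheta_0=\sum s_\nu\chi(I)\,d\theta$.

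The form $d\vartheta_0$ extends by zero across $\Sigma$, and up to sign its class is Poincar\'e dual to $\sum s_\nu[\Sigma_\nu]$. Hence $d\vartheta_0=d\vartheta_1$ for a smooth form $\vartheta_1$ on $M'$. This form is closed near $\Sigma$. After adding an exact form, we may assume that near $\Sigma$ it is pulled back from $\Sigma$.

The vector field $\xi$ defined by $\iota_\xi\omega=\vartheta_0-\vartheta_1$ is symplectic on $M'\setminus\Sigma$. Near $\Sigma_\nu$ it is the sum of $s_\nu\partial_I$ and a smooth vector field on $\Sigma_\nu$. For small $\tau>0$ its time-$\tau$ flow is therefore defined on $M\setminus\Sigma$, is $C^0$-close to the inclusion, and has image disjoint from the tubes $\{I<s_\nu\tau\}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-four}}]
We may assume that $N$ has finite volume. Attach two successive thin collars to $M$, obtaining compact symplectic manifolds $M\subset M'\subset M''$ with $\Vol(M'')<\Vol(N)$. Let $\cS$ and $G$ be given by Corollary~\ref{cor-nested} and Lemma~\ref{lem-generic}, applied to $M''$ and $N$. The sets $Y=\Int M''$ and $O=Y\setminus M'$ satisfy the assumptions of Lemma~\ref{lem-push}. Thus there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $Y$ with $\psi(G\cap Y)\subset O$. Write $\cS_1=\psi(\cS\cap Y)$ and $G_1=\psi(G\cap Y)$.

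By the second part of the same lemma, there are finitely many embedded symplectic discs $D_j\subset Y$, with boundary in $O$, whose classes generate $H_2(Y,O;\R)$ as a convex cone. After a small perturbation, they avoid $G_1$ and meet $\cS_1$ and one another transversally, in finitely many interior points. Move these points into $O$ by a compactly supported Hamiltonian isotopy that fixes $G_1$ and the circles $\partial D_j$. Let $\psi'$ be its time-one map, and set
\[
\Sigma'=\psi'\Bigl(\cS_1\cup\bigcup_jD_j\Bigr)\cap M' .
\]
After a further small perturbation of $\psi'$, this is a properly embedded symplectic surface, transverse to $\partial M'$ and to $\partial M$. It has no closed components.

Under the isomorphism $H_2(Y,O)\cong H_2(M',\partial M')$, each $[D_j]$ is a sum of classes of components $\Sigma'_\nu$ of $\Sigma'$. Hence $-\sum_\nu[\Sigma'_\nu]$ is a non-negative combination of the $[\Sigma'_\nu]$, and Lemma~\ref{lem-open} applies. It embeds $M\setminus\Sigma'$ into a compact subset of $\Int M'\setminus\Sigma'$. The map $(\psi'\circ\psi)^{-1}$ takes this set to a compact subset of $M''\setminus\cS$, which embeds into $N$. So $\Sigma=\Sigma'\cap M$ is the required surface.
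\end{proof}

For the two remaining theorems we push the graph outward in stages. Let $M_1\subset M_2\subset\cdots$ be a strictly increasing sequence of concentric homothetic closed ellipsoids in $\R^4$, and put $M_0=\emptyset$. Let $G$ be a graph in an open set containing them. Applying Lemma~\ref{lem-push} successively with
\[
Y=\Int M_{l+1}\setminus M_{l-1},\qquad O=\Int M_{l+1}\setminus M_l ,
\]
we obtain Hamiltonian diffeomorphisms $\psi_l$, compactly supported in $\Int M_{l+1}\setminus M_{l-1}$, such that $\psi_l\circ\dots\circ\psi_1(G)$ is disjoint from $M_l$. The maps $J_l=\psi_1^{-1}\circ\dots\circ\psi_l^{-1}$ then satisfy
\begin{equation}\label{eq-stages}
J_l(M_l)\subset M_{l+1}\setminus G,\qquad J_{l'}=J_l\ \text{ on }M_l\ \text{ for }l'\geq l .
\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-space}}]
Let $\cS$ and $G$ be given by Propositions~\ref{prop-packing} and~\ref{prop-cutting} and Lemma~\ref{lem-generic}, with $M=\R^4$ and $N=Z^4(1)$. Take for $M_l$ the closed ball of radius $l$. By~\eqref{eq-stages}, the maps $J_l$ stabilize to a symplectic embedding $J:\R^4\to\R^4\setminus G$. Then $\Sigma_0=J^{-1}(\cS)$ is a properly embedded symplectic surface in $\R^4$. The map $J$ takes compact subsets of $\R^4\setminus\Sigma_0$ to compact subsets of $\R^4\setminus\cS$, and these embed into $Z^4(1)$. Now set $\Sigma=\Sigma_0\times\C^{n-2}$.
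\end{proof}

For Theorem~\ref{thm-ball} we use two known results on thin ellipsoids.
\begin{itemize}
\item (Schlenk~\cite[\S1.3.2, Theorem 3]{Sch}.) If $N$ is a connected symplectic manifold of finite volume and $v<\Vol(N)$, then some ellipsoid of volume larger than $v$ embeds symplectically into $N$.
\item (Buse and Hind~\cite[Theorem 1.1]{BH}.) For every ellipsoid $E_0$ there is a number $S$ such that $E(a_1,\dots,a_n)\semb E_0$ whenever $\max a_j/\min a_j>S$ and the volume of $E(a_1,\dots,a_n)$ is smaller than that of $E_0$.
\end{itemize}
As in~\cite{Sch}, the passage from dimension four to dimension $2n$ is made by controlling the functions that define the ellipsoids.

\begin{proof}[{\bf Proof of Theorem~\ref{thm-ball}}]
Write $E=E(a_1,\dots,a_n)$, and assume again that $N$ has finite volume. Choose $\lambda>1$ with $\lambda^n\Vol(E)<\Vol(N)$. By the two results above, for sufficiently small $t>0$,
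\begin{equation}\label{eq-thin}
E':=E(\lambda ta_1,\ \lambda a_2/t,\ \lambda a_3,\dots,\lambda a_n)\ \semb\ N .
\end{equation}
Consider the functions on $\C^2$
\[
Q=\frac{\pi|z_1|^2}{a_1}+\frac{\pi|z_2|^2}{a_2},\qquad Q'=\frac{\pi|z_1|^2}{ta_1}+\frac{t\pi|z_2|^2}{a_2},
\]
whose corresponding sublevel sets have equal volumes. Choose an integer $k$ with $4/k<\lambda-1$, and set
\[
M_l=\{Q\leq l/k\},\qquad N_l=\{Q'<(l+1)/k\},\qquad 1\leq l\leq k+3 .
\]
Let $\cS$ and $G$ be given by Corollary~\ref{cor-nested} and Lemma~\ref{lem-generic} for these sets. Let $J=J_{k+2}$ be as in~\eqref{eq-stages}, and put $\Sigma_0=J^{-1}(\cS)$. Near $M_{k+2}$ this is a smooth symplectic surface without closed components.

Apply Lemma~\ref{lem-open} to $M_k\subset M'$, where $M'$ is a sublevel set of $Q$ between $M_k$ and $M_{k+1}$ whose boundary is transverse to $\Sigma_0$. The homological condition holds since $H_2(M',\partial M')=0$. We obtain a symplectic embedding $\iota$ of $M_k\setminus\Sigma_0$ into a compact subset of $M_{k+1}\setminus\Sigma_0$, with $\iota(M_l\setminus\Sigma_0)\subset M_{l+1}$ for $l\leq k$. The image of $J\circ\iota$ lies in a compact subset of $M_{k+2}\setminus\cS$. Let $\phi$ be the embedding of this compact set given by Corollary~\ref{cor-nested}.

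The composition $\Phi=\phi\circ J\circ\iota$ maps $M_l\setminus\Sigma_0$ into $N_{l+2}$ for $1\leq l\leq k$. Therefore
\[
Q'\circ\Phi<Q+4/k<Q+\lambda-1\quad\text{on }M_k\setminus\Sigma_0 .
\]
Put $\Sigma=(\Sigma_0\times\C^{n-2})\cap E$, which is a properly embedded codimension-two symplectic submanifold of $E$. For $z\in E\setminus\Sigma$ we have
\[
Q'\bigl(\Phi(z_1,z_2)\bigr)+\sum_{j\geq3}\frac{\pi|z_j|^2}{a_j}<\lambda .
\]
Thus $\Phi\times\mathrm{Id}$ embeds $E\setminus\Sigma$ symplectically into $E'$, and~\eqref{eq-thin} finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} P. Biran. {\it Lagrangian barriers and symplectic embeddings,} Geom. Funct. Anal. 11 (2001), 407--464.

\bibitem{BH} O. Buse, R. Hind. {\it Ellipsoid embeddings and symplectic packing stability,} Compos. Math. 149 (2013), 889--902.

\bibitem{Gr} M. Gromov. Partial differential relations, Springer, Berlin, 1986.

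\bibitem{G} L. Guth. {\it Symplectic embeddings of polydisks,} Invent. Math. 172 (2008), 477--489.

\bibitem{HKHO1} P. Haim-Kislev, R. Hind, Y. Ostrover. {\it On the existence of symplectic barriers,} arXiv:2301.01822.

\bibitem{HKHO2} P. Haim-Kislev, R. Hind, Y. Ostrover. {\it Quantitative results on symplectic barriers,} arXiv:2404.19396.

\bibitem{K} A. B. Katok. {\it Ergodic perturbations of degenerate integrable Hamiltonian systems,} Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 539--576.

\bibitem{LM} F. Lalonde, D. McDuff. {\it The geometry of symplectic energy,} Ann. of Math. 141 (1995), 349--371.

\bibitem{OS} E. Opshtein, F. Schlenk. {\it Liouville polarizations and the rigidity of their Lagrangian skeleta in dimension 4,} arXiv:2407.09408.

\bibitem{SSVZ} K. Sackel, A. Song, U. Varolgunes, J. J. Zhu. {\it On certain quantifications of Gromov's non-squeezing theorem,} with an appendix by J. Brendel, arXiv:2105.00586.

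\bibitem{Sch} F. Schlenk. Embedding problems in symplectic geometry, De Gruyter Expositions in Mathematics 40, Walter de Gruyter, Berlin, 2005.

\bibitem{T} W. Thurston. {\it The theory of foliations of codimension greater than one,} Comment. Math. Helv. 49 (1974), 214--231.

\end{thebibliography}
\end{document}
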